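\documentclass[11pt,a4paper]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=2.6cm]{geometry}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem*{heuristic}{Heuristic}
\newcommand{\ZZ}{\mathbb Z}\newcommand{\RR}{\mathbb R}
\newcommand{\PP}{\mathbb P}\newcommand{\EE}{\mathbb E}\newcommand{\LL}{\mathbb L}
\newcommand{\bP}{\mathbf P}\newcommand{\bE}{\mathbf E}\newcommand{\hP}{\widehat{\mathbf P}}
\newcommand{\Pn}{\mathbf P_{n,h}^{\omega,\beta}}\newcommand{\Zn}{Z_{n,h}^{\omega,\beta}}
\newcommand{\cA}{\mathcal A}\newcommand{\cE}{\mathcal E}\newcommand{\cF}{\mathcal F}
\newcommand{\cG}{\mathcal G}\newcommand{\cJ}{\mathcal J}\newcommand{\cO}{\mathcal O}
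\newcommand{\cQ}{\mathcal Q}\newcommand{\cR}{\mathcal R}\newcommand{\rQ}{\mathrm Q}
\newcommand{\sC}{\mathsf C}\newcommand{\sA}{\mathsf A}\newcommand{\sE}{\mathsf E}
\newcommand{\tO}{\widetilde O}\newcommand{\one}{\mathbf 1}\newcommand{\dd}{\mathrm d}

\title{Boundary fluctuations of a two-dimensional polymer\\ in a repulsive i.i.d.\ environment}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
\noindent We consider the simple random walk on $\ZZ^2$ in which every visited site $x$ contributes a factor $e^{\beta\omega_x-h}<1$, where $\omega$ is a quenched, bounded i.i.d.\ field. After $n$ steps the range is close to a disc of radius $\rho\asymp n^{1/4}$. We determine the roughness exponent of its boundary: for almost every $\omega$, the mean distance to the best fitting circle is $\rho^{1/3}\asymp n^{1/12}$, up to powers of $\log n$. This is the exponent predicted for a contact line on a disordered substrate, and the planar counterpart of the scale $n^{2/9}$ found by Bouchot in dimension one. We also prove that these fluctuations are frozen: the environment determines the range up to a mean boundary displacement that is polylogarithmic. Finally, we expand the log-partition function up to an error $n^{1/6+o(1)}$.
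\end{abstract}

\section{Introduction}

Let $(S_k)_{k\ge0}$ be the simple symmetric random walk on $\ZZ^2$, with law $\bP$ when started at $0$ and $\bP_x$ when started at $x$. Its range is $\cR_n=\{S_0,\dots,S_n\}$. The \emph{environment} is an i.i.d.\ family $\omega=(\omega_x)_{x\in\ZZ^2}$ with law $\PP$, independent of the walk. The quenched \emph{polymer measure} is
\[
\dd\Pn(S)=\frac1{\Zn}\exp\Big(\sum_{x\in\cR_n}(\beta\omega_x-h)\Big)\dd\bP(S),
\]
where $\Zn$ is the normalizing constant. The parameters $h,\beta>0$ are fixed, and we assume throughout that
\begin{equation}\label{hyp}
\omega_0\text{ is bounded},\qquad \EE[\omega_0]=0,\qquad \EE[\omega_0^2]=1,\qquad \beta\operatorname{ess\,sup}\omega_0<h .
\end{equation}
Thus every site is repulsive, with a random strength.

On $\ZZ$ the range is an interval, whose length is asymptotically $c_hn^{1/3}$ with $c_h=(\pi^2/h)^{1/3}$ \cite{BHTW}. Bouchot identified the effect of the disorder on its two endpoints.

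\begin{theorem}[\cite{Bou}]\label{th:1d}
Consider the model on $\ZZ$, for a centered environment with unit variance and a finite moment of some order larger than $3$. In a suitable coupling, there are random variables $u_*,\mathcal U,\mathcal V,f_2,f_3$, depending only on the environment, such that almost surely
\[
\log\Zn=-\tfrac32hc_hn^{1/3}+f_2n^{1/6}+(f_3+o(1))n^{1/9},
\]
and the endpoints of $\cR_n$ are $-u_*n^{1/3}+\mathcal Un^{2/9}$ and $(c_h-u_*)n^{1/3}+\mathcal Vn^{2/9}$, up to errors $o(n^{2/9})$ in $\Pn$-probability.
\end{theorem}

The proof rests on gambler's ruin formulas for the law of the range. In the plane there is no such formula, and the two endpoints become an interface. Our goal is to find the scale that replaces $n^{2/9}$.

\subsection{About the homogeneous setting}

Let $j$ be the first zero of the Bessel function $J_0$, and put
\[
\rho=\rho_n=\Big(\frac{j^2n}{4\pi h}\Big)^{1/4}.
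\]
For $\beta=0$, Donsker and Varadhan \cite{DV} proved that $\log Z_{n,h}^{\omega,0}\sim-j\sqrt{\pi hn}$. The range is then close to a disc of radius $\rho$ \cite{Bol,Szn}; see \cite{Pov,BC,DFSX} for higher dimensions. Ding, Fukushima, Sun and Xu \cite{DFSX} showed that the boundary of the range stays within $\rho^{1-\varepsilon}$ of a circle, for some $\varepsilon>0$, and has at most $\rho(\log\rho)^C$ sites. They raised the problem of finding the true scale of the boundary fluctuations. We solve the corresponding problem in the presence of disorder.

\subsection{First result: the roughness exponent}

We write $B(z,r)$ for the open Euclidean disc. When a disc is compared with a subset of $\ZZ^2$, it is identified with its lattice points. Define
\[
\Delta_n=\frac1{2\pi\rho}\ \inf_{z\in\RR^2,\ r>0}\big|\cR_n\,\triangle\,B(z,r)\big| .
\]
This is the area between the boundary of the range and the best fitting circle, per unit length.

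\begin{theorem}\label{th:main}
Assume \eqref{hyp}. There is $\kappa<\infty$ such that $\PP$-a.s., for all large $n$,
\[
\Pn\Big(n^{1/12}(\log n)^{-\kappa}\le\Delta_n\le n^{1/12}(\log n)^{\kappa}\Big)\ge1-e^{-n^{1/6}} .
\]
\end{theorem}

In terms of the radius, $\Delta_n=\rho^{1/3+o(1)}$, however small $\beta>0$ is.

\begin{heuristic}
In dimension $d$, deform a ball of radius $\rho$ smoothly, moving its boundary by $u$. Modulo translations, the ball is a nondegenerate minimizer of the Donsker--Varadhan functional, so this costs about $u^2\rho^{d-2}$. The boundary sweeps about $u\rho^{d-1}$ sites, on which the field gains about $(u\rho^{d-1})^{1/2}$. The two terms balance at $u=\rho^{(3-d)/3}$. For $d=1$ this gives the displacement $n^{2/9}$ and the energy $n^{1/9}$ of Theorem~\ref{th:1d}. For $d=2$ it gives the displacement $n^{1/12}$ and the energy $n^{1/6}$.
\end{heuristic}

\subsection{Further results: the environment selects the range}

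The fluctuations in Theorem~\ref{th:main} are not thermal. Let
\[
\mathcal D_n(\omega)=\big\{x\in\ZZ^2:\ \Pn(x\in\cR_n)\ge1/2\big\}.
\]

\begin{theorem}\label{th:frozen}
Assume \eqref{hyp}. There is $\kappa<\infty$ such that, for all large $n$,
\[
\EE\,\bE_{n,h}^{\omega,\beta}\big[\,|\cR_n\,\triangle\,\mathcal D_n(\omega)|\,\big]\le n^{1/4}(\log n)^\kappa .
\]
\end{theorem}

So two independent polymers in the same environment typically differ by $n^{1/4+o(1)}$ sites, while each differs from every disc by at least $n^{1/3-o(1)}$ sites.

Our last result describes the position of the disc. Let $t_z$ be the hitting time of $B(z,\rho)$, and set
\[
\Gamma_n(z)=\beta\!\!\sum_{x\in B(z,\rho)}\!\!\omega_x+\log\bE\Big[\exp\Big(\sum_{x\in\cR_{t_z}}(\beta\omega_x-h)\Big)\Big],\qquad \Gamma_n^*=\max_{z\in\ZZ^2,\ |z|_\infty\le2n}\Gamma_n(z).
\]
The first term is the reward found in the disc, and the second accounts for the cost of reaching it.

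\begin{theorem}\label{th:exp}
Assume \eqref{hyp}. There are $\kappa<\infty$ and deterministic numbers $c_n=j\sqrt{\pi hn}+O(n^{1/4}(\log n)^\kappa)$ such that $\PP$-a.s., for all large $n$,
\[
\big|\log\Zn+c_n-\Gamma_n^*\big|\le n^{1/6}(\log n)^\kappa .
\]
Moreover, with $\Pn$-probability at least $1-e^{-n^{1/6}}$, there is $z\in\ZZ^2$ such that
\[
|\cR_n\,\triangle\,B(z,\rho)|\le n^{1/3}(\log n)^\kappa\qquad\text{and}\qquad\Gamma_n(z)\ge\Gamma_n^*-n^{1/6}(\log n)^\kappa .
\]
\end{theorem}

\subsection{Comments on the results}

\paragraph{The surface term.} The heuristic compares energies of order $\rho^{2/3}$. But the boundary of the range has a microscopic structure, whose free energy we only know up to $\rho^{1+o(1)}$. An expansion with this error, combined with the sharp quantitative Faber--Krahn inequality, gives $\Delta_n\le\rho^{1/2+o(1)}$ and no lower bound.

We never compute this free energy. We represent the polymer as a walk avoiding obstacles, and slide the columns of $\ZZ^2$ by integer amounts, carrying along both the obstacles and the field. This deforms the clearing in which the walk lives, and preserves its microstructure except where two neighbouring columns slide by different amounts. The main work is to show that, for a suitable rounding, these defects cost only a power of $\log n$ each on average, and that the remaining change of energy is governed by the second variation at the disc.

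\paragraph{What is not proved.} Our upper bound concerns the area of the symmetric difference, not the Hausdorff distance. We do not obtain a limit law, and the powers of $\log n$ are not optimized. Assumption \eqref{hyp} is stronger than that of Theorem~\ref{th:1d}; it makes the obstacle representation available.

\subsection{Related works}

\paragraph{Non-directed polymers.} The model was introduced by Huang \cite{Hua} and studied on $\ZZ$ in \cite{BHTW,Bou}. In dimension $d\ge2$, the papers \cite{BTW,TW} treat heavy-tailed fields with parameters depending on $n$. We know of no earlier determination of the boundary fluctuations of the disordered model for $d\ge2$.

\paragraph{Link with disordered interfaces.} A deformation of the disc with wave number $k$ costs an energy proportional to $|k|$. This is the elasticity of a contact line \cite{JdG}. For a contact line on a disordered substrate, the Imry--Ma argument \cite{IM} predicts the equilibrium exponent $1/3$; see \cite{PV,HM}. Exact exponents were proved by Dembin, Elboim and Peled \cite{DEP} for ground states of height functions with a quadratic gradient energy in a Brownian environment. We take from that work and from \cite{DEHP} the idea of shifting a surface together with its environment and then using concentration. There, the shift changes the energy by an explicit amount. Here there is neither a height function nor an exact identity. Our lower bound is also in the spirit of Aizenman and Wehr \cite{AW}.

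\paragraph{Link with Bernoulli obstacles.} The obstacle representation of the disordered model is pointed out in \cite{Bou}. Our open sites play the role of the ``truly open'' sites of \cite{DFSX}. Quantitative Faber--Krahn inequalities were used for the homogeneous model in \cite{Bol,BC,DFSX2}. We use the strengthening of \cite{BDV} due to Allen, Kriventsov and Neumayer \cite{AKN}.

\subsection{Outline of the paper}

Section~\ref{sec:red} reduces the polymer to a random set that we call a droplet. Section~\ref{sec:main} proves the three theorems from two deterministic propositions on the deformation of droplets. These are proved in Sections~\ref{sec:cost} and~\ref{sec:dir}. Appendix~\ref{app} contains a stability estimate for the disc.

\section{Reduction to a droplet}\label{sec:red}

Constants $c,C$ depend only on $h$, $\beta$ and the law of $\omega_0$, and $n$ is always large. We write $Z=\Zn$ and fix
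\[
\ell=\lceil\log n\rceil^2,\qquad\Lambda=\ell^{10}\rho,\qquad s=\ell^5\rho^{2/3}.
\]
We write $f\lessapprox g$ for $f\le\ell^Cg$, and $f=\tO(g)$ for $|f|\lessapprox g$. We use the sets
\[
\sC=B(0,\rho-s),\quad B=B(0,\rho),\quad D=B(0,\rho+2s),\quad\LL=[-3n,3n]^2\cap\ZZ^2,
\]
and polar coordinates $(r,\vartheta)$. For a finite $A\subset\ZZ^2$, let $\partial A$ be the set of edges with exactly one endpoint in $A$, let $\omega(A)=\sum_{x\in A}\omega_x$, and let
\[
\alpha(A)=\min_{z\in\ZZ^2}|A\,\triangle\,(z+B)| .
\]

\subsection{A rewriting of the partition function}

Put $V_x=h-\beta\omega_x$ and $V(A)=\sum_{x\in A}V_x$. By \eqref{hyp}, the $V_x$ lie in a compact subinterval of $(0,\infty)$. Given $\omega$, let $\rQ$ be the law of a random set $\cO\subset\ZZ^2$ of \emph{obstacles}, such that the sites are \emph{vacant} (not in $\cO$) independently with probabilities $e^{-V_x}$. If $\tau$ is the hitting time of $\cO$, then
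\[
Z=\rQ\otimes\bP(\tau>n),
\]
and $\Pn$ is the law of the walk under $\hP=\rQ\otimes\bP(\,\cdot\mid\tau>n)$.

Let $\cE(f,f')=\sum_e\nabla_ef\,\nabla_ef'$ be the Dirichlet form of $\ZZ^2$, with $\cE(f)=\cE(f,f)$, and let $\|\cdot\|$ be the $\ell^2$ norm. For a finite set $U$, let $\mu(U)$ be the minimum of $\cE(f)/\|f\|^2$ over functions supported in $U$. Let $\phi_U\ge0$ be a minimizer with $\|\phi_U\|^2=n/4$. The transition operator killed outside $U$ has norm $1-\mu(U)/4$, so
\begin{equation}\label{surv}
\frac{\phi_U(x)}{\max\phi_U}\Big(1-\frac{\mu(U)}4\Big)^k\le\bP_x(S_0,\dots,S_k\in U)\le|U|^{1/2}e^{-k\mu(U)/4}.
\end{equation}
Note that $(1-\mu/4)^n\ge ce^{-n\mu/4}$ when $\mu\le C\rho^{-2}$. For $t>0$, the eigenvalue equation gives
\begin{equation}\label{trunc}
\cE(\phi_U\wedge t)\le\cE(\phi_U,\phi_U\wedge t)=\mu(U)\langle\phi_U,\phi_U\wedge t\rangle .
\end{equation}
The \emph{energy} of $U$, and its optimal value in the continuum, are
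\[
\cJ(U)=\tfrac n4\mu(U)+h|U|,\qquad\cJ_*=2\pi h\rho^2=j\sqrt{\pi hn}.
\]

To pass to the continuum, cut every unit square along the same diagonal, and let $\tilde f$ be the piecewise affine interpolation of $f$. Then
\[
\int|\nabla\tilde f|^2=\cE(f),\qquad0\le\|f\|^2-\int\tilde f^2\le C\cE(f).
\]
The open set $\tilde U=\{\widetilde{\one_U}>0\}$ has area $|U|+O(|\partial U|)$. By the Faber--Krahn inequality, an open set $G$ of area $\pi R^2$ has Dirichlet eigenvalue $\lambda_1(G)\ge j^2/R^2$, so
\begin{equation}\label{FK}
\tfrac n4\lambda_1(G)+h|G|\ge\frac{nj^2}{4R^2}+h\pi R^2=\cJ_*+h\pi\big(R-\rho^2/R\big)^2 .
\end{equation}
Taking $G=\tilde U$ gives
\begin{equation}\label{dFK}
\mu(U)\ge c/|U|,\qquad\cJ(U)\ge\cJ_*-C|\partial U| .
\end{equation}

Let $\mu_0=j^2/\rho^2$. Let $\Phi$ be the positive multiple of $J_0(jr/\rho)$ with $\int_B\Phi^2=n/4$. We regard it as a function on the whole plane, and put $\Phi_+=\Phi\one_B$. It satisfies
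\[
(\Delta+\mu_0)\Phi=0,\qquad\Phi'(\rho)=-\sqrt h,\qquad|\nabla^k\Phi|\le C_k\rho^{1-k}.
\]
We also need the radial function $W=h-|\nabla\Phi|^2+\mu_0\Phi^2$, for which
\[
W(\rho)=0,\qquad W'(\rho)=2h/\rho,\qquad|\nabla^kW|\le C_k\rho^{-k}.
\]

\subsection{Restricting the configurations}

Let $U_*=\LL\setminus\cO$, let $\Sigma$ be the union of all $\ell\times\ell$ squares of sites contained in $U_*$, and let
\[
\Omega_*=\{x\in U_*:\ d(x,\Sigma)\le\ell^3\}.
\]
We show that $\Omega_*$ approximates the range and nearly minimizes the energy. This takes three lemmas.

\begin{lemma}\label{lem:flux}
With $\PP$-probability at least $1-n^{-2}$, we have $|\omega(A)|\le C|\partial A|\log n$ for all $A\subset\LL$.
\end{lemma}

\begin{proof}
Let $\mathfrak a$ be the potential kernel of the walk \cite[Section 4.4]{LL}, and put $u=\frac14\sum_{y\in\LL}\omega_y\mathfrak a(\cdot-y)$. Then $\omega(A)$ is the sum of the outward increments of $u$ along $\partial A$. The increments of $\mathfrak a$ at $x$ are $O(1/(1+|x|))$. So each $\nabla_eu$ is a linear combination of the $\omega_y$ whose squared coefficients sum to at most $C\log n$. Apply Hoeffding's inequality to the $O(n^2)$ edges meeting $\LL$.
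\end{proof}

\begin{lemma}\label{lem:decay}
Let $|U|\le n^3$, $R\ge1$ and $k=\lceil R^2\ell\rceil$. Assume $\mu(U\setminus A)\ge R^{-2}$, and put $U'=\{x\in U:d(x,A)\le R\ell\}$. Then
\[
\bP_x(S_0,\dots,S_k\in U)\le e^{-c\ell}\qquad\text{for }x\in U\setminus U'.
\]
If in addition $k\mu(U)\le1$, then $\mu(U')\le\mu(U)+n^{-10}$.
\end{lemma}

\begin{proof}
The walk reaches $A$ within $k$ steps with probability at most $Ce^{-c\ell}$, by Azuma's inequality. It stays in $U\setminus A$ with probability at most $n^{3/2}e^{-\ell/4}$, by \eqref{surv}. If $k\mu(U)\le1$, the lower bound in \eqref{surv} now gives $\phi_U\le Ce^{-c\ell}\max\phi_U$ outside $U'$. Use $\phi_U\one_{U'}$ as a test function.
\end{proof}

\begin{lemma}\label{lem:def}
For every $\cO$,
\[
\mathsf D:=\tfrac n4\mu(U_*)+h|\Sigma|-\cJ_*\ \ge\ \tfrac h4\ell\,|\partial\Sigma|-C\ell^3\rho .
\]
Moreover, $\mu(U\setminus\Sigma)\ge\ell^{-4}$ for every $U\subset U_*$.
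\end{lemma}

\begin{proof}
Joining each site to a nearest point of $U_*^c$, we obtain, for $f$ supported in $U_*$,
\begin{equation}\label{poinc}
\sum_{x:\ d_\infty(x,U_*^c)\le3\ell}f(x)^2\le C\ell^3\cE(f).
\end{equation}
A site outside $\Sigma$ is within sup-distance $\ell$ of $U_*^c$, so the last assertion follows.

Let $I\subset\Sigma$ be the set of sites at sup-distance more than $2\ell$ from $U_*^c$. Each edge of $\partial\Sigma$ is followed by a straight segment of $\ell$ sites of $\Sigma\setminus I$. Segments pointing in the same direction are disjoint, so $|\Sigma\setminus I|\ge\ell|\partial\Sigma|/4$. It remains to prove
\begin{equation}\label{Iineq}
\tfrac n4\mu(U_*)+h|I|\ge\cJ_*-C\ell^3\rho .
\end{equation}
We may assume $\mu(U_*)\le C\rho^{-2}$ and $|I|\le C\rho^2$. Put $\phi=\phi_{U_*}$ and $M=\langle\phi,\phi\wedge1\rangle$. By \eqref{trunc} and \eqref{poinc},
\[
M^2\le\tfrac n4\|\phi\wedge1\|^2\le C\rho^4(\rho^2+\ell^3\rho^{-2}M).
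\]
Hence $M\le C\rho^3$ and $\cE(\phi\wedge1)\le C\rho$.

Let $f=(\phi-1)_+$. Then $\cE(f)\le\cE(\phi)$ and $\|f\|^2\ge n/4-2M$, so the Rayleigh quotient of $\tilde f$ is at most $\mu(U_*)(1+C/\rho)$. By \eqref{poinc} for $\phi\wedge1$, at most $C\ell^3\rho$ sites within sup-distance $3\ell$ of $U_*^c$ have $\phi>1$. So $\{\tilde f>0\}$ has area at most $|I|+C\ell^3\rho$, and \eqref{FK} gives \eqref{Iineq}.
\end{proof}

\begin{proposition}\label{prop:apriori}
On the event of Lemma~\ref{lem:flux}, we have $|\log Z+\cJ_*|\le\Lambda$. With $\hP$-probability at least $1-e^{-2\rho}$,
\[
\mu(\Omega_*)\le\mu(U_*)+n^{-10},\qquad\max\big\{\cJ(\Omega_*)-\cJ_*,\ |\partial\Omega_*|,\ |\cR_n\,\triangle\,\Omega_*|\big\}\le\Lambda/2 .
\]
\end{proposition}

\begin{proof}
The test function $\Phi_+$ gives $\cJ(B)\le\cJ_*+C\rho$. Ask that $B$ be vacant, send the walk to a maximum of $\phi_B$ in at most $2\rho$ steps, and use \eqref{surv}. This gives
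\begin{equation}\label{Zlow}
Z\ge\exp(-\cJ_*-C\rho\log n).
\end{equation}
At most $(Cn^2)^P$ sets $A\subset\LL$ have $|\partial A|=P$. Each satisfies $\rQ(\Sigma=A)\le e^{-h|A|+CP\log n}$. Since $e^{-n\mu(U_*)/4}=e^{-\cJ_*+h|\Sigma|-\mathsf D}$, Lemma~\ref{lem:def} gives
\begin{equation}\label{moment}
\rQ\big[e^{-n\mu(U_*)/4+\mathsf D/2}\big]\le e^{-\cJ_*+C\ell^3\rho}\sum_{P\ge0}e^{CP\log n-h\ell P/8}\le2e^{-\cJ_*+C\ell^3\rho}.
\end{equation}
As $\mathsf D\ge-C\ell^3\rho$, a bound of the same form holds without the term $\mathsf D/2$. With \eqref{surv} and \eqref{Zlow}, this proves the estimate on $Z$ and shows that $\hP(\mathsf D>\ell^4\rho)\le e^{-3\rho}$. It also shows that, for any event $\mathcal B$,
\begin{equation}\label{negl}
\bP(\tau>n,\mathcal B)\le e^{-n\mu(U_*)/4-\ell^4\rho}\ \text{ for all }\cO\quad\Longrightarrow\quad\hP(\mathcal B)\le e^{-3\rho}.
\end{equation}

Suppose now that $\mathsf D\le\ell^4\rho$. Then $|\partial\Sigma|\le C\ell^3\rho$, so $|\Omega_*\setminus\Sigma|$ and $|\partial\Omega_*|$ are at most $C\ell^9\rho$. Lemma~\ref{lem:decay}, with $A=\Sigma$ and $R=\ell^2$, gives the bound on $\mu(\Omega_*)$. The bound on $\cJ(\Omega_*)$ follows.

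Let $k=\ell^5$ and $M=\lceil\ell^4\rho\rceil$. If $|\cR_n\setminus\Omega_*|>(M+1)k$, there are $M$ times before $n-k$, at least $k$ apart, at which the walk is outside $\Omega_*$. By Lemma~\ref{lem:decay}, the killed $k$-step operator, restricted to starting points outside $\Omega_*$, has $\ell^2$ norm at most $Cne^{-c\ell}$. So the $\bP$-probability of this event and of $\{\tau>n\}$ is at most
\[
Cn\cdot n^M(Cne^{-c\ell})^Me^{-(n-Mk)\mu(U_*)/4}\le e^{-n\mu(U_*)/4-M},
\]
and \eqref{negl} applies.

Finally, under $\hP$ and given the walk, the sites outside $\cR_n$ are vacant independently, each with probability at most $e^{-c}$. Take a union bound over the $e^{C\ell^3\rho\log n}$ possible sets $\Sigma$. It shows that $|\Sigma\setminus\cR_n|\le\ell^4\rho$, outside an event of probability $e^{-3\rho}$.
\end{proof}

\subsection{Droplets}

Call a finite set $U$ \emph{centered} if $|U\,\triangle\,B|\le\alpha(U)+\ell\Lambda$. The following lemma is proved in Appendix~\ref{app}.

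\begin{lemma}\label{lem:stab}
Let $U$ be centered, with $|\partial U|\le\Lambda$ and $\cJ(U)\le\cJ_*+\Lambda$. Put $v=\tilde\phi_U-\Phi$. Then
\begin{gather}
|U\,\triangle\,B|\le C\rho\sqrt\Lambda,\qquad|\mu(U)-\mu_0|\le C\rho^{-3}\sqrt\Lambda,\label{st1}\\
\int_{\tilde U}\big(|\nabla v|^2+\rho^{-2}v^2\big)+\rho^{-2}\int_{\RR^2}(\tilde\phi_U-\Phi_+)^2\le C\Lambda,\label{st2}\\
\sC\subset U,\qquad|U\setminus B(0,\rho+s/2)|\le C\Lambda\rho/s,\qquad\mu\big(U\cap B(0,\rho+s)\big)\le\mu(U)+n^{-10}.\label{st3}
\end{gather}
\end{lemma}

\begin{definition}
A \emph{droplet} is a connected, centered set $\Omega\subset\ZZ^2$ such that
\[
\sC\subset\Omega\subset B(0,\rho+s),\qquad|\partial\Omega|\le\Lambda,\qquad\cJ(\Omega)\le\cJ_*+\Lambda .
\]
\end{definition}

Call a site \emph{open} if it is vacant and lies within distance $\ell^3$ of a vacant $\ell\times\ell$ square. For $z\in\ZZ^2$, let $z+\Omega_z$ be the connected component of $z$ among the open sites of $B(z,\rho+s)$. The set $\Omega_z$ depends only on the obstacles in $z+D$. Let $T_z$ be the hitting time of $z+D$, and let $\cG_z$ be the event that
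\[
\Omega_z\text{ is a droplet},\quad|\cR_n\,\triangle\,(z+\Omega_z)|\le C\Lambda,\quad\mu(\Omega_z)\le\mu(U_*)+2n^{-10},\quad T_z\le\rho^{5/2}.
\]
From now on, the centre $z$ always ranges over the sites with $|z|_\infty\le2n$.

\begin{proposition}\label{prop:red}
On the event of Lemma~\ref{lem:flux}, we have $\hP\big(\bigcup_z\cG_z\big)\ge1-e^{-\rho}$.
\end{proposition}

\begin{proof}
Work on the event of Proposition~\ref{prop:apriori}. Let $z=z(\cO)$ attain the minimum in $\alpha(\Omega_*)$, and apply Lemma~\ref{lem:stab} to $\Omega_*-z$. The disc $z+B$ meets $\cR_n$, so $|z|_\infty\le2n$. Therefore $\Omega_*\cap B(z,\rho+s)$ is exactly the set of open sites of that disc.

This set contains $z+\sC$. Its other components have at most $C\rho s$ sites, so by \eqref{dFK} they do not carry the principal eigenvalue. Hence $\mu(\Omega_z)\le\mu(\Omega_*)+n^{-10}$. It follows that $\cJ(\Omega_z)\le\cJ(\Omega_*)+1$, and clearly $|\partial\Omega_z|\le|\partial\Omega_*|+C\rho\le\Lambda$. By \eqref{dFK},
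\[
h|\Omega_*\setminus(z+\Omega_z)|\le\cJ(\Omega_*)-\cJ(\Omega_z)+1\le C\Lambda .
\]
So $\Omega_z$ is centered, and the first three properties in $\cG_z$ hold.

By \eqref{st3} and \eqref{dFK}, $\mu(\Omega_*\setminus(z+D))\ge\rho^{-4/3}\ell^{-6}$. Apply Lemma~\ref{lem:decay} to $U=U_*\setminus(z+D)$ with $A=\Sigma$ and $R=\ell^2$. Either $\mu(U)>\ell^{-5}$, or $\mu(U)\ge\mu(\Omega_*\setminus(z+D))-n^{-10}$. In both cases $\mu(U)\ge\rho^{-7/5}$. Thus \eqref{surv} gives
\[
\bP(\tau>n,\ T_z>\rho^{5/2})\le Cn^2\exp\big(-c\rho^{11/10}+C\rho^{1/2}-n\mu(U_*)/4\big),
\]
and we conclude by \eqref{negl}.
\end{proof}

\section{Proof of the main results}\label{sec:main}

\subsection{Deforming a droplet}

A \emph{shift} is a function $N:\ZZ\to\ZZ$ with $|N|\le s/2$ and $N(t)=0$ for $|t|>4\rho/5$. For a site $x$, write $N(x)=N(x_1)\one_{\{x_2>0\}}$. For a finite set $A\supset\sC$, put
\[
A^N=\{y\in\ZZ^2:\ y-N(y)e_2\in A\}.
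\]
In column $t$, the upper half of $A$ moves up by $N(t)$, and sites are inserted or deleted near the horizontal axis. Thus $|A^N|-|A|=\sum_tN(t)$. The map
\[
\varpi(x)=x+N(x)e_2
\]
is a bijection from $\ZZ^2\setminus\sC$ onto $\ZZ^2\setminus\sC^N$, and it sends $A\setminus\sC$ onto $A^N\setminus\sC^N$.

We build shifts from test functions. A Lipschitz function $H$ on $D$ is \emph{admissible} if, on the circle $\{r=\rho\}$, it vanishes outside the arc $\{|x_1|\le4\rho/5,\ x_2>0\}$. We then define a function $g_H$ on $\RR$, vanishing for $|t|>4\rho/5$, by
\[
H(x)=-g_H(x_1)\,\partial_2\Phi(x)\quad\text{on this arc}.
\]
Note that $|\partial_2\Phi|\ge c$ on the arc. We say that $H$ has \emph{size} $(a,K)$ if
\[
|H|\le C_0a,\qquad|\nabla H|\le C_0Ka/\rho,\qquad\sum_{e\subset D}(\nabla_eH)^2\le C_0Ka^2 .
\]
Here $C_0$ is a fixed constant, large enough for the explicit functions used below. One should think of $a$ as an amplitude and of $K$ as a wave number.

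These definitions refer to the upward direction. Rotating the lattice gives three more directions, to which everything below applies.

\begin{proposition}\label{prop:cost}
There is a constant $p\ge5$ with the following property. For every droplet $\Omega$ there is a linear functional $L_\Omega$ on admissible functions such that, if $H$ has size $(a,K)$ with $1\le a\le\sqrt\rho$ and $1\le K\le\rho/s$, then
\[
\cJ(\Omega^N)\le\cJ(\Omega)+L_\Omega(H)+\ell^p\big(Ka^2+\rho^{2/3}\big)
\]
for at least one of the shifts $N=\lfloor g_H+\theta\rfloor$, $\theta\in[0,1)$.
\end{proposition}

For a given $H$, there are at most $C\rho$ such shifts.

\begin{proposition}\label{prop:dir}
After increasing $p$, there is a deterministic list of at most $\rho$ functions, each admissible for one of the four directions and of size $(1,K)$ for some $1\le K\le\rho/s$, with the following property. For every droplet with $\alpha(\Omega)\ge\ell^p\rho^{4/3}$, some function $H$ in the list satisfies
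\[
L_\Omega(H)\le-\frac{\sqrt K\,\alpha(\Omega)}{\ell\rho}.
\]
\end{proposition}

We prove these two propositions in Sections~\ref{sec:cost} and~\ref{sec:dir}.

\subsection{Comparing partition functions}

A \emph{reference disc} is a disc $B'$ with $\sC\subset B'\subset B(0,\rho+s)$. Fix such a disc, a number $w\ge\rho^{1/4}$, and a deterministic family $\cA$ of droplets such that
\begin{equation}\label{class}
|\Omega\,\triangle\,B'|\le\rho w\qquad\text{for all }\Omega\in\cA .
\end{equation}
Whether $\rQ(\Omega_z=\Omega)$ vanishes depends neither on $z$ nor on $\omega$. We discard the droplets for which it does, and assume that some remain. Define
\[
\cF_z(\omega)=V(z+B')+\log\sum_{\Omega\in\cA}\rQ(\Omega_z=\Omega)\,e^{-n\mu(\Omega)/4}.
\]
The law of $\cF_z$ does not depend on $z$. Let $\mathsf m$ be a median.

\begin{lemma}\label{lem:conc}
The function $\cF_z$ does not depend on the field in $z+\sC$, and
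\[
\PP\big(|\cF_z-\mathsf m|>t\sqrt{\rho w}\big)\le4e^{-ct^2}\qquad(t>0).
\]
\end{lemma}

\begin{proof}
Take $z=0$. Then $e^{\cF_0}$ is the sum over $\Omega\in\cA$ of the weights
\[
e^{V(B'\setminus\Omega)-V(\Omega\setminus B')}\ \rQ(\Omega_0=\Omega\mid\Omega\text{ is vacant})\ e^{-n\mu(\Omega)/4}.
\]
Such a weight involves only the field in
\[
I_\Omega=(\Omega\,\triangle\,B')\cup\{x\notin\Omega:\ d(x,\Omega)\le2\ell^3\}.
\]
This set is disjoint from $\sC$, and $|I_\Omega|\le\rho w+C\ell^6\Lambda\le2\rho w$. Changing one $\omega_x$ changes the weight by a bounded factor, because the obstacle probabilities stay away from $0$ and $1$.

Choose $\Omega$ with probability proportional to its weight, and let $\gamma_x(\omega)$ be the probability that $x\in I_\Omega$. Jensen's inequality gives, for all $\omega,\omega'$,
\[
\cF_0(\omega')\ge\cF_0(\omega)-C\sum_x\gamma_x(\omega)\one_{\{\omega_x\ne\omega'_x\}},\qquad\sum_x\gamma_x(\omega)^2\le2\rho w .
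\]
So $\cF_0(\omega)>u+t\sqrt{\rho w}$ forces $\omega$ to be at convex distance $d_T\ge ct$ from the event $E=\{\cF_0\le u\}$. Talagrand's inequality $\PP(E)\,\PP(d_T(\cdot,E)\ge t)\le e^{-t^2/4}$ \cite[Theorem 4.1.1]{Tal} now gives both tails.
\end{proof}

The next lemma separates the droplet from the piece of trajectory that leads to it. Let
\[
q_z=\rQ\otimes\bP(S_k\notin\cO\text{ for all }k<T_z).
\]
Given $z$ and a shift $N$, put $\omega^N_{z+x}=\omega_{z+\varpi(x)}$ for $x\notin\sC$. This is again an i.i.d.\ field, so $\cF_z(\omega^N)$ has the same law as $\cF_z(\omega)$.

\begin{lemma}\label{lem:two}
We have
\begin{equation}\label{up}
Z\,\hP(\cG_z,\ \Omega_z\in\cA)\le q_z\exp\big(-h|B'|+\beta\omega(z+B')+\cF_z(\omega)+s\big).
\end{equation}
If $\cJ(\Omega^N)\le\cJ(\Omega)+\delta$ for all $\Omega\in\cA$, then
\begin{equation}\label{low}
Z\ge q_z\exp\big(-h|B'|+\beta\omega(z+(B')^N)+\cF_z(\omega^N)-\delta-Cs\big).
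\end{equation}
\end{lemma}

\begin{proof}
Apply the Markov property at $T_z$. For the obstacle configurations allowed by $\cG_z$, \eqref{surv} bounds the probability of surviving the remaining steps, of which there are at least $n-\rho^{5/2}$, by $e^{s-n\mu(\Omega_z)/4}$. Survival before $T_z$ involves only obstacles outside $z+D$, whereas $\Omega_z$ involves only obstacles inside. This proves \eqref{up}.

For \eqref{low}, put the origin of coordinates at $z$. Let $\Psi(\cO)$ be the maximum of $e^{-n\mu(U)/4}$ over the vacant sets $U$ with $B(0,\rho-2s)\subset U\subset D$, and let $\Psi=0$ if there is no such set. We first show that
\begin{equation}\label{Psi}
Z\ge e^{-Cs}q_z\,\rQ[\Psi].
\end{equation}
Let $U$ be such a set, and put $B^-=B(0,\rho-3s)$. Start the walk at a maximum of $\phi_U$. Within $Cs^2$ steps it leaves the annulus $D\setminus B^-$ with probability at least $3/4$. Since $s^2\mu(U)=o(1)$, optional stopping for $(1-\mu(U)/4)^{-k}\phi_U(S_k)$ shows that $\phi_U(x)\ge\frac12\max\phi_U$ for some $x\in B^-$.

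From any point of $B^-$, the walk hits $x$ before leaving $B(0,\rho-2s)$ with probability at least $\rho^{-C}$. This follows from the Harnack inequality \cite[Section 6.3]{LL} along a chain of $O(\log\rho)$ discs. By \eqref{surv}, we get $\bP_{x'}(\tau>n)\ge\rho^{-C}\Psi(\cO)$ for all $x'\in B^-$.

For each $y\in D$, fix a path in $D$ from $y$ to $B^-$ of length at most $Cs$. After time $T_z$, force the walk to follow the path starting at $S_{T_z}$. The function $\Psi$ is decreasing in $\cO\cap D$. By the Harris inequality, asking that this path be vacant therefore costs at most a factor $e^{-Cs}$ in $\rQ[\Psi]$. This proves \eqref{Psi}.

Now let $\cO'=\{x\notin\sC:\varpi(x)\in\cO\}$. This set is independent of $\cO\cap\sC^N$. It has the law of the obstacles in the field $\omega^N$, conditioned on $\sC$ being vacant. Hence
\[
\sum_{\Omega\in\cA}\rQ\big(\Omega_0(\cO')=\Omega\big)e^{-n\mu(\Omega)/4}=\exp\big(\cF_0(\omega^N)-V((B')^N\setminus\sC^N)\big).
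\]
If $\sC^N$ is vacant and $\Omega_0(\cO')=\Omega\in\cA$, then $\Omega^N$ is vacant for $\cO$, and so
\[
\Psi(\cO)\ge e^{-n\mu(\Omega^N)/4}\ge\exp\big(-n\mu(\Omega)/4-\delta+h|(B')^N|-h|B'|\big).
\]
These events are disjoint for distinct $\Omega$. Summing over them and using \eqref{Psi} gives \eqref{low}.
\end{proof}

Call $(\cA,B',w,N,\delta)$ a \emph{test} if \eqref{class} holds and $\cJ(\Omega^N)\le\cJ(\Omega)+\delta$ for all $\Omega\in\cA$. Put
\[
X_z(B',N)=\omega(z+(B')^N)-\omega(z+B').
\]
Dividing \eqref{up} by \eqref{low} and applying Lemma~\ref{lem:conc} twice gives the following.

\begin{corollary}\label{cor:test}
Let $t\ge\log n$, and fix a deterministic list of at most $e^{t^2}$ tests. With $\PP$-probability at least $1-n^{-2}$, for every $z$ and every test in the list,
\[
\hP(\cG_z,\ \Omega_z\in\cA)\le\exp\big(\delta-\beta X_z(B',N)+Ct\sqrt{\rho w}+Cs\big).
\]
\end{corollary}

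In the rest of this section we discard finitely many events of $\PP$-probability $O(n^{-2})$ for each $n$. The Borel--Cantelli lemma then gives the almost sure statements.

\subsection{Proof of the upper bound in Theorem~\ref{th:main}}

Put $w_+=\ell^{p+5}\rho^{1/3}$. Let $w$ be a power of $2$ with $w_+\le w\le C\sqrt\Lambda$. Consider a droplet with $\rho w/4\le\alpha(\Omega)\le\rho w/2$. As it is centered, $|\Omega\,\triangle\,B|\le\rho w$.

Let $H$, of size $(1,K)$, be given by Proposition~\ref{prop:dir}. Apply Proposition~\ref{prop:cost} to $aH$, where
\[
a=w\,\ell^{-p-2}K^{-1/2}\in[1,\sqrt\rho\,].
\]
We obtain a shift $N$ such that
\[
\cJ(\Omega^N)-\cJ(\Omega)\le-\tfrac14w^2\ell^{-p-3}+w^2\ell^{-p-4}+\ell^p\rho^{2/3}\le-w^2\ell^{-p-4}=:\delta .
\]
Only polynomially many pairs $(w,N)$ arise in this way. Grouping the droplets accordingly, we obtain a polynomial list of tests with $B'=B$. By \eqref{st1}, they cover all droplets with $\alpha(\Omega)\ge\rho w_+$.

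Each $X_z(B,N)$ is a signed sum of at most $\rho w$ field variables. By Hoeffding's inequality, we may assume that all of them are at most $\ell\sqrt{\rho w}$ in absolute value. Corollary~\ref{cor:test} with $t=\log n$ then bounds each probability by
\[
\exp\big(-w^2\ell^{-p-4}+C\ell\sqrt{\rho w}+Cs\big)\le\exp(-2\ell\rho^{2/3}).
\]
Together with Proposition~\ref{prop:red}, this gives
\begin{equation}\label{upper}
\hP\Big(\bigcup_z\cG_z\cap\{|\Omega_z\,\triangle\,B|\le2\rho w_+\}\Big)\ge1-e^{-\ell\rho^{2/3}}.
\end{equation}
On this event, $|\cR_n\,\triangle\,(z+B)|\le3\rho w_+$ for some $z$. Since $\rho\asymp n^{1/4}$, the upper bound follows.\qed

\subsection{Proof of the lower bound in Theorem~\ref{th:main}}

Take $p$ to be an integer, and put
\[
K=\ell^{6p},\qquad a=\ell^{-p}(\rho/K)^{1/3},\qquad w=a/\ell .
\]
Suppose that $\cG_z$ holds and that $\cR_n$ differs from some disc by at most $\rho w/2$ sites. Then $|\Omega_z\,\triangle\,B'|\le\rho w$ for a disc $B'$ with integer centre and integer radius. By \eqref{st1}, $B'$ is a reference disc. There are polynomially many such discs.

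Cut $[-\rho/2,\rho/2]$ into $K$ equal intervals, and let $g_i$ be the tent function of height $a$ on the $i$-th one. For $I\subset\{1,\dots,K\}$, put $g_I=\sum_{i\in I}g_i$. The function
\[
H_I(x)=-g_I(x_1)\,\one_{\{x_2>0\}}\big(1-10K|r-\rho|/\rho\big)_+\,\partial_2\Phi(x)
\]
is admissible and has size $(a,K)$, and $g_{H_I}=g_I$. For each droplet, one of the numbers $L_\Omega(\pm H_I)$ is nonpositive. By Proposition~\ref{prop:cost}, one of the shifts $N=\lfloor\pm g_I+\theta\rfloor$ therefore satisfies
\[
\cJ(\Omega^N)\le\cJ(\Omega)+\delta,\qquad\delta=\ell^p(Ka^2+\rho^{2/3})=2\ell^p\rho^{2/3}.
\]
So for each pair $(B',I)$, the droplets with $|\Omega\,\triangle\,B'|\le\rho w$ are covered by at most $C\rho$ tests with these shifts. Altogether there are at most $e^K$ tests, and Corollary~\ref{cor:test} applies with $t=\sqrt K$.

We now choose $I$ according to the environment, so that both signs are favourable. Fix $z$ and $B'$. The $2K$ variables $X_z(B',\pm\lfloor g_i\rfloor)$ are signed sums of the field over disjoint sets, each of cardinality of order $a\rho/K$. Let $I$ be the set of indices $i$ for which both of them exceed $\sqrt{a\rho/K}$. By the central limit theorem, each index belongs to $I$ with probability at least $c$, independently of the others. Hence $|I|\ge cK/2$, except with probability $e^{-c'K}$. We may assume that this holds for all $z$ and $B'$.

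The shift $\lfloor\pm g_I+\theta\rfloor$ differs from $\pm\lfloor g_I\rfloor$ by at most $1$ in each column. By Hoeffding's inequality, we may assume that this changes $X_z$ by at most $C\sqrt{K\rho}$, simultaneously for all $z$, $B'$, subsets $I$, signs and $\theta$. So every test attached to the chosen $I$ has
\[
\beta X_z(B',N)\ge c\sqrt{K\rho a}=c\,\ell^{3p/2}\rho^{2/3}.
\]
This is much larger than each of $\delta$, $s$ and $t\sqrt{\rho w}=\sqrt{K\rho a/\ell}$. Sum the bound of Corollary~\ref{cor:test} over $z$, $B'$ and these $C\rho$ tests, and use Proposition~\ref{prop:red}. We obtain
\[
\Pn\big(2\pi\Delta_n\le w/2\big)\le e^{-\ell\rho^{2/3}},
\]
which proves the lower bound.\qed

\subsection{Proof of Theorems~\ref{th:frozen} and~\ref{th:exp}}

\begin{proof}[Proof of Theorem~\ref{th:frozen}]
Put $p_x=\Pn(x\in\cR_n)$. Then
\[
\bE_{n,h}^{\omega,\beta}|\cR_n\,\triangle\,\mathcal D_n|=\sum_x\min(p_x,1-p_x)\le2\sum_xp_x(1-p_x).
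\]
We have $\partial p_x/\partial\omega_x=\beta p_x(1-p_x)$, and this quantity changes by at most a constant factor as $\omega_x$ ranges over a bounded interval. Replace $\omega_x$ by an independent copy $\omega_x'$, and let $p_x'$ be the resulting probability. Then
\[
\EE[\omega_xp_x]=\tfrac12\EE[(\omega_x-\omega_x')(p_x-p_x')]\ge c\,\EE[p_x(1-p_x)].
\]
On the other hand, $\sum_x\omega_xp_x=\bE_{n,h}^{\omega,\beta}[\omega(\cR_n)]$. On the events of Lemma~\ref{lem:flux} and Proposition~\ref{prop:apriori},
\[
\omega(\cR_n)\le\omega(\Omega_*)+C\Lambda\le C\Lambda\log n .
\]
In all cases $\omega(\cR_n)\le Cn$. Hence $\sum_x\EE[p_x(1-p_x)]\le C\Lambda\log n$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{th:exp}]
Let $\cA$ be the family of droplets with $|\Omega\,\triangle\,B|\le2\rho w_+$, take $B'=B$, and put $c_n=h|B|-\mathsf m$. Continuing the walk from $z+D$ to $z+B$ along a fixed path of length at most $Cs$ shows that
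\[
\Gamma_n(z)=\beta\omega(z+B)+\log q_z+O(s).
\]
By Lemma~\ref{lem:conc}, we may assume that $\cF_z=\mathsf m+\tO(\rho^{2/3})$ for all $z$. Lemma~\ref{lem:two}, with $N=0$ and $\delta=0$, then gives
\[
Z\ge e^{-c_n+\Gamma_n^*-\tO(\rho^{2/3})},\qquad Z\,\hP(\cG_z,\ \Omega_z\in\cA)\le e^{-c_n+\Gamma_n(z)+\tO(\rho^{2/3})}.
\]
Summing over all $z$ and using \eqref{upper} proves the expansion. Summing over the $z$ with $\Gamma_n(z)<\Gamma_n^*-\ell^C\rho^{2/3}$, for a large $C$, proves the last assertion. Finally, $\Gamma_n^*=\tO(\rho)$ by Lemma~\ref{lem:flux}, so Proposition~\ref{prop:apriori} gives $c_n=\cJ_*+\tO(\rho)$.
\end{proof}

\section{The cost of a deformation: proof of Proposition~\ref{prop:cost}}\label{sec:cost}

Fix a droplet $\Omega$, and write $\phi=\phi_\Omega$, $\mu=\mu(\Omega)$ and $v=\tilde\phi-\Phi$. The function $v$ carries the microstructure of the boundary, and its energy is only $\tO(\rho)$. We will transport $v$ with the shift, leave $\Phi$ in place, and add a correction that restores the boundary condition.

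\subsection{Rewriting the energy}

Let $\bar\Omega$ be the set of sites within sup-distance $1$ of $\Omega$, and put
\[
\|f\|_*^2=\sum_{e\subset\bar\Omega}(\nabla_ef)^2+\rho^{-2}\sum_{x\in\bar\Omega}f(x)^2 .
\]
Then
\begin{equation}\label{vstar}
\|v\|_*^2\le C\Lambda .
\end{equation}
Indeed, the sites of $\Omega$ and the edges meeting $\Omega$ are controlled by \eqref{st2}, since $|\nabla\tilde\Phi-\nabla\Phi|\le C/\rho$. There are $O(\Lambda)$ other terms, and each is bounded.

For $U\subset D$, define
\[
\cQ_U(f,f')=\sum_{e\cap U\ne\emptyset}\nabla_ef\,\nabla_ef'-\mu_0\sum_{x\in U}f(x)f'(x),\qquad\mathsf b(U)=\frac12\sum_{e\in\partial U}(\nabla_e\Phi)^2,
\]
and $\cQ_U(f)=\cQ_U(f,f)$. Note that $|\cQ_\Omega(f,f')|\le C\|f\|_*\|f'\|_*$.

Let $\psi$ be supported in $U$, with $\|\psi\|\le C\rho^2$. The function $\Phi$ solves the discrete eigenvalue equation up to $O(\rho^{-3})$, so $\cQ_U(\psi,\Phi)=O(1)$. Also $\frac12\sum_{e\ni x}(\nabla_e\Phi)^2=|\nabla\Phi(x)|^2+O(\rho^{-2})$, so $\cQ_U(\Phi)=\sum_U(h-W)+\mathsf b(U)+O(1)$. Expanding $\cQ_U(\psi-\Phi)$, we obtain
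\begin{equation}\label{ident}
\cE(\psi)-\mu_0\|\psi\|^2+h|U|=\cQ_U(\psi-\Phi)+\sum_{x\in U}W(x)-\mathsf b(U)+O(1).
\end{equation}

Let $\sA=\{|r-\rho|\le5s\}$. Let $\eta$ be the radial function that vanishes for $r\le\rho-3s$, equals $1$ for $r\ge\rho-2s$, and is affine in between. For an admissible $H$, write $g(x)=g_H(x_1)\one_{\{x_2>0\}}$ and
\[
H^\flat=H-\eta\,(H+g\,\partial_2\Phi).
\]
The linear functional of the proposition is
\begin{equation}\label{Ldef}
L_\Omega(H)=2\cQ_\Omega(v,H^\flat)-2(\mu-\mu_0)\langle\phi,H\rangle+\sum_x(\one_\Omega-\one_B)(x)\,g(x)\,\partial_2W(x).
\end{equation}

Suppose now that $H$ has size $(a,K)$, and put
\[
\epsilon=Ka/\rho=o(1),\qquad\mathsf e=Ka^2+\rho^{2/3}.
\]
On $\sA\cap D$, both $g$ and $H+g\partial_2\Phi$ are $C\epsilon$-Lipschitz, and the latter vanishes on $\{r=\rho\}$. Since $Ks\le\rho$, it follows that
\begin{equation}\label{Hflat}
|H^\flat|\le Ca,\qquad|\nabla H^\flat|\le C\epsilon,\qquad\|H^\flat\|_*^2\le CKa^2 .
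\end{equation}

Choose $\theta$ uniformly in $[0,1)$ and, independently, an integer $m$ uniformly in $[0,\rho/10]$. Let $\sE$ be the corresponding expectation, and put $N=\lfloor g_H+\theta\rfloor$. Then $\sE N=g_H$. Call the pair of columns $(t,t+1)$ \emph{cut} if $N(t)\ne N(t+1)$. This has probability at most $C\epsilon$, and in that case the two values differ by $1$.

\subsection{Control of the rounding error}

The rounding error $N-g$ is a difference of two sawtooth functions. We smooth it at a scale that grows with $\phi$, by setting
\[
\zeta(x)=\sum_{k\ge1}\frac{\sin\big(2\pi k(g(x)+\theta)\big)-\sin(2\pi k\theta)}{\pi k}\,e^{-2\pi k\epsilon\phi(x)} .
\]
For almost every $\theta$, we have $\zeta=N-g$ at all sites where $\phi=0$. By the maximum principle for the Poisson kernel, $|\zeta|\le1$. Also $\sE\zeta(x)=0$.

\begin{lemma}\label{lem:saw}
We have $\sE\sum_{e\subset\bar\Omega\cap\sA}(\nabla_e\zeta)^2\le C\epsilon\Lambda$.
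\end{lemma}

\begin{proof}
For an edge $e\subset\bar\Omega\cap\sA$, let $\phi_e$ be the smaller value of $\phi$ at its endpoints, and put $d_e=\epsilon(1+|\nabla_e\phi|)$. Parseval's identity in $\theta$ gives
\[
\sE(\nabla_e\zeta)^2\le C\sum_{k\ge1}\min(k^{-2},d_e^2)\,e^{-4\pi k\epsilon\phi_e}\le C\min\Big(d_e,\frac{d_e^2}{\epsilon\phi_e}\Big)\le C\epsilon\,\frac{1+(\nabla_e\phi)^2}{1+\phi_e}.
\]
Since $|\nabla_e\phi|\le C+|\nabla_ev|$, it suffices by \eqref{vstar} to prove that
\begin{equation}\label{invphi}
\sum_{x\in\Omega\cap\sA}\frac1{1+\phi(x)}\le C\Lambda .
\end{equation}
Let $t\ge1$, and let $x\in\Omega\cap\sA$ satisfy $\phi(x)\le t$. By the eigenvalue equation, $\phi\le4t$ at the neighbours of $x$. As $|\nabla\Phi|\ge c$ on $\sA$,
\[
c\le\sum_{e\ni x}(\nabla_e\Phi)^2\le2\sum_{e\ni x}\Big[\big(\nabla_e(\phi\wedge4t)\big)^2+(\nabla_ev)^2\Big].
\]
By \eqref{trunc}, $\cE(\phi\wedge4t)\le4t\mu\sum_x\phi(x)\le Ct\rho$. So there are at most $C(t\rho+\Lambda)$ such sites $x$. Summing over dyadic $t\le C\rho^2$ proves \eqref{invphi}.
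\end{proof}

\subsection{Construction of a test function}

On $\bar\Omega$, define the correction
\[
\hat H(x)=(1-\eta(x))H(x)+\eta(x)\Big[\Phi(x)-\Phi\big(x+(g(x)+\zeta(x))e_2\big)\Big].
\]
By Taylor's formula, $\hat H=H^\flat-\eta\zeta\,\partial_2\Phi-\eta\mathsf R$, where on $\sA$
\[
|\mathsf R|\le Ca^2/\rho,\qquad|\nabla_e\mathsf R|\le C\frac a\rho\,|\nabla_e(g+\zeta)|+C\frac{a^2}{\rho^2}.
\]
The annulus has $O(\rho s)$ sites, and $|\nabla\eta|\le1/s$. So Lemma~\ref{lem:saw} gives
\[
\sE\|\eta\zeta\,\partial_2\Phi\|_*^2\lessapprox Ka+\frac\rho s,\qquad\sE\|\eta\mathsf R\|_*^2\lessapprox\frac{Ka^4}{\rho^2}+\frac{a^4}{\rho s}\lessapprox\frac{a^4}{\rho s}.
\]
In particular, $\sE\|\hat H\|_*^2\lessapprox\mathsf e$. Put $u=v+\hat H$ and expand $\cQ_\Omega(u)$. The cross term between $v$ and $\eta\zeta\partial_2\Phi$ has mean zero. The one between $v$ and $\eta\mathsf R$ has mean $\tO(a^2)$, by \eqref{vstar}. Hence
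\begin{equation}\label{step1}
\sE\,\cQ_\Omega(u)=\cQ_\Omega(v)+2\cQ_\Omega(v,H^\flat)+\tO(\mathsf e).
\end{equation}

Let $\sigma(y)=y-N(y_1)\one_{\{y_2>m\}}e_2$. The sites with $|y_1|\le4\rho/5+1$ and $|y_2|\le\rho/5$ lie well inside $\sC$. So $\Omega^N=\sigma^{-1}(\Omega)$, whatever the value of $m$. Our test function is
\[
\psi=(\Phi+u\circ\sigma)\one_{\Omega^N}.
\]
Let $y\notin\Omega^N$ be adjacent to $\Omega^N$, and put $x=\sigma(y)$. Then $x\in\bar\Omega\setminus\Omega$ and $y=\varpi(x)$. At $x$ we have $\phi=0$, $\eta=1$ and $g+\zeta=N$, so $u(x)=-\Phi(y)$. Therefore
\begin{equation}\label{bc}
\psi-\Phi=u\circ\sigma\quad\text{at both endpoints of every edge meeting }\Omega^N .
\end{equation}

\medskip\noindent\emph{The norm of $\psi$.} We claim that, for almost every $\theta$ and all $m$,
\begin{equation}\label{psinorm}
\|\psi-\phi-H\one_\Omega\|\lessapprox a\rho^{5/6}.
\end{equation}
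On $B(0,\rho-4s)$, this difference equals $(v+H)\circ\sigma-(v+H)$. Its norm there is at most $Ca\|v+H\|_*\lessapprox a\rho^{2/3}$. Elsewhere it is supported in $\sA$, and equals $\phi\circ\sigma-\phi+O(a)$. Since $\sum_{e\subset\sA}(\nabla_e\phi)^2\le C\rho s$, its norm there is at most $Ca\sqrt{\rho s}$. This proves \eqref{psinorm}. Consequently,
\begin{equation}\label{psinorm2}
\|\psi\|^2=\tfrac n4+2\langle\phi,H\rangle+\tO(a\rho^{17/6})=\tfrac n4\big(1+O(a/\rho)\big).
\end{equation}

\subsection{Conclusion of the proof}

We compare the three terms on the right of \eqref{ident} for $(\psi,\Omega^N)$ and for $(\phi,\Omega)$.

\medskip\noindent\emph{The quadratic term.} Call \emph{band} the set $\{|x_2-m|\le Ca\}$, and let $\|\cdot\|_{*,m}$ be the norm $\|\cdot\|_*$ restricted to it. Away from the band, $\sigma$ is one-to-one and maps edges to edges, with one exception. An edge joining a cut pair of columns is mapped to a diagonal, which we replace by two edges of $\bar\Omega$.

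In the band, $\sigma$ repeats or omits at most $Ca$ sites of each column, and each edge is used a bounded number of times. The edge from height $m$ to height $m+1$ is mapped to a vertical segment of length at most $Ca$, on which we use the Cauchy--Schwarz inequality. Altogether,
\[
\cQ_{\Omega^N}(u\circ\sigma)\le\cQ_\Omega(u)+C\sum_{\substack{e\subset\bar\Omega\\e\text{ meets a cut pair}}}(\nabla_eu)^2+Ca\|u\|_{*,m}^2 .
\]
The function $v$ does not depend on $(\theta,m)$, and $\hat H$ does not depend on $m$. So the last two terms have expectation at most
\[
C\Big(\epsilon+\frac{a^2}\rho\Big)\|v\|_*^2+C\Big(1+\frac{a^2}\rho\Big)\sE\|\hat H\|_*^2\lessapprox\mathsf e .
\]
With \eqref{step1} and \eqref{bc}, we get
\begin{equation}\label{step2}
\sE\,\cQ_{\Omega^N}(\psi-\Phi)\le\cQ_\Omega(v)+2\cQ_\Omega(v,H^\flat)+\tO(\mathsf e).
\end{equation}

\noindent\emph{The boundary term.} An edge of $\partial\Omega$ that does not join a cut pair is mapped by $\varpi$ to an edge of $\partial\Omega^N$. In doing so, $(\nabla_e\Phi)^2$ changes by $O(a/\rho)$. Hence
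\begin{equation}\label{step3}
\sE\,\mathsf b(\Omega^N)\ge\mathsf b(\Omega)-C(\epsilon+a/\rho)\Lambda\ge\mathsf b(\Omega)-\tO(\mathsf e).
\end{equation}

\noindent\emph{The volume term.} The set $B^N\triangle B$ has $O(\rho a)$ sites, on which $W=O(a/\rho)$. So $\sum_{B^N}W=\sum_BW+O(a^2)$. Moreover,
\[
\sum_{\Omega^N}W-\sum_{B^N}W=\sum_x(\one_\Omega-\one_B)(x)\,W\big(x+N(x)e_2\big).
\]
This sum has $O(\rho s)$ nonzero terms. Taylor's formula and $\sE N=g$ give
\begin{equation}\label{step4}
\sE\sum_{\Omega^N}W=\sum_\Omega W+\sum_x(\one_\Omega-\one_B)\,g\,\partial_2W+O(a^2).
\end{equation}

Insert \eqref{step2}, \eqref{step3} and \eqref{step4} in \eqref{ident}, and fix a value of $(\theta,m)$ for which the resulting inequality holds without the expectation. Since $\cE(\phi)=\mu n/4$,
\[
\cE(\psi)-\mu\|\psi\|^2=\big[\cE(\psi)-\mu_0\|\psi\|^2\big]-\big[\cE(\phi)-\mu_0\|\phi\|^2\big]-(\mu-\mu_0)\big(\|\psi\|^2-\tfrac n4\big).
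\]
By \eqref{st1}, $|\mu-\mu_0|\lessapprox\rho^{-5/2}$. So the error term in \eqref{psinorm2} contributes $\tO(a\rho^{1/3})=\tO(\mathsf e)$. We obtain
\[
\cE(\psi)-\mu\|\psi\|^2\le\Xi:=L_\Omega(H)-h\big(|\Omega^N|-|\Omega|\big)+\ell^C\mathsf e .
\]
By \eqref{vstar}, \eqref{Ldef} and \eqref{Hflat}, $|\Xi|\lessapprox\rho a$. Using $\psi$ as a test function on $\Omega^N$, and \eqref{psinorm2} once more,
\[
\tfrac n4\big(\mu(\Omega^N)-\mu\big)\le\frac{n/4}{\|\psi\|^2}\,\Xi=\Xi+\tO(a^2).
\]
This is the inequality of Proposition~\ref{prop:cost}.\qed

\section{Finding a good deformation: proof of Proposition~\ref{prop:dir}}\label{sec:dir}

We keep the notation of Section~\ref{sec:cost}. Put
\[
\rho_1=\rho-4s,\qquad B_1=B(0,\rho_1),\qquad F(\vartheta)=v(\rho_1,\vartheta).
\]
We show that $F$ determines both the shape of $\Omega$ and the functional $L_\Omega$, with mean errors $\tO(\rho^{1/3})$. We then test $L_\Omega$ against Bessel functions.

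\subsection{The profile of the boundary}

As $\Omega$ is connected, $\tilde\Omega=\{\tilde\phi>0\}$. Let $\rho+f(\vartheta)$ be the first zero of $\tilde\phi$ on the ray of angle $\vartheta$, so that $|f|\le2s$.

\begin{lemma}\label{lem:profile}
We have
\[
\big|\tilde\Omega\,\triangle\,\{r<\rho+f(\vartheta)\}\big|\lessapprox\rho^{4/3},\qquad\int_0^{2\pi}|\sqrt h\,f-F|\,\dd\vartheta\lessapprox\rho^{1/3}.
\]
\end{lemma}

\begin{proof}
Let $E(\vartheta)=\int_{\rho_1}^\infty\one_{\tilde\Omega}|\nabla v|\,\dd r$. By \eqref{st2} and the Cauchy--Schwarz inequality,
\[
\int_0^{2\pi}E\,\dd\vartheta\le C\rho^{-1}\sqrt{\Lambda\rho s}\lessapprox\rho^{1/3}.
\]
On the part of the ray beyond $\rho+f$,
\[
0=\int\partial_r\tilde\phi\,\dd r=\int\one_{\tilde\Omega}\,(\Phi'+\partial_rv)\,\dd r .
\]
Since $\Phi'\le-c$ on $\sA$, this part of the ray meets $\tilde\Omega$ in a set of length at most $CE(\vartheta)$. This proves the first bound. At the first zero, $v=-\Phi(\rho+f)=\sqrt hf+O(s^2/\rho)$, and this value differs from $F(\vartheta)$ by at most $E(\vartheta)$. As $s^2/\rho\lessapprox\rho^{1/3}$, the second bound follows.
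\end{proof}

Let $K_0=\lfloor\rho/s\rfloor$ and $\mathcal K=\{k\in\ZZ:|k|\le K_0,\ |k|\ne1\}$. Let $F^\circ$ be the projection of $F$ on the Fourier modes in $\mathcal K$. The trace inequality on $B_1$ and \eqref{st2} give
\[
\sum_k(1+|k|)\,|\hat F_k|^2\le C\Lambda .
\]
So the modes $|k|>K_0$ have total $L^2$ norm at most $C\sqrt{\Lambda/K_0}\lessapprox\rho^{1/3}$. The modes $\pm1$ of $F/\sqrt h$ add up to $y\cdot(\cos\vartheta,\sin\vartheta)$, for a vector $y$ with $|y|\le C\sqrt\Lambda$. The boundary of $B(y,\rho)$ has polar equation $r=\rho+y\cdot(\cos\vartheta,\sin\vartheta)+O(\Lambda/\rho)$. Lemma~\ref{lem:profile} therefore implies
\begin{equation}\label{asym}
\alpha(\Omega)\le C\rho\,\|F^\circ\|_{L^1}+\tO(\rho^{4/3}).
\end{equation}

\subsection{Identifying the first variation}

For $H\in C^2(D)$, put
\[
\mathsf Q(H)=\int_{B_1}\big(\nabla v\cdot\nabla H-\mu_0vH\big)+\int_0^{2\pi}F(\vartheta)H(\rho_1,\vartheta)\,\dd\vartheta .
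\]

\begin{lemma}\label{lem:first}
Let $H$ be admissible, with
\begin{equation}\label{smooth}
|H|\lessapprox1,\qquad|\nabla H|\lessapprox\rho^{-1},\qquad|\nabla^2H|\lessapprox\rho^{-3/2}.
\end{equation}
Then
\[
L_\Omega(H)=2\mathsf Q(H)-2(\mu-\mu_0)\int_B\Phi H+\tO(\rho^{1/3}).
\]
\end{lemma}

\begin{proof}
We treat the three terms of \eqref{Ldef} in turn.

As in \eqref{Hflat}, $|H^\flat|+\rho|\nabla H^\flat|\lessapprox1$. So the annulus $\sA$ contributes $\tO(\|v\|_*\sqrt{\rho s}/\rho)=\tO(\rho^{1/3})$ to $\cQ_\Omega(v,H^\flat)$. It contributes at most as much to the integral over $B_1$ in $\mathsf Q(H)$. Inside the annulus, that is for $r<\rho-5s$, we have $H^\flat=H$. Replacing sums by integrals there costs $\tO(1)$. Indeed, interpolation changes $\nabla H$ by $\tO(\rho^{-3/2})$ and $\nabla\Phi$ by $O(\rho^{-1})$, while $\|v\|_*\lessapprox\rho^{1/2}$.

Next, \eqref{st2} gives $\langle\phi,H\rangle=\int_B\Phi H+\tO(\rho^{5/2})$. Since $|\mu-\mu_0|\lessapprox\rho^{-5/2}$, the second term has the stated form, up to $\tO(1)$.

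On the circle $\{r=\rho\}$, we have $H=\sqrt h\,g\,x_2/\rho$ and $\partial_2W=2hx_2/\rho^2$. So $g\,\partial_2W=2\sqrt hH/\rho$ there. Both sides are $\tO(\rho^{-2})$-Lipschitz on $\sA\cap D$, so on this set
\[
g\,\partial_2W=\frac{2\sqrt h}\rho H(\rho_1,\vartheta)+\tO(s/\rho^2).
\]
Using $|\partial\Omega|\le\Lambda$ to pass to an integral, and then Lemma~\ref{lem:profile}, the third term equals
\[
\frac{2\sqrt h}\rho\int(\one_{\tilde\Omega}-\one_B)H(\rho_1,\vartheta)\,\dd x+\tO(\rho^{1/3})=2\int_0^{2\pi}F(\vartheta)H(\rho_1,\vartheta)\,\dd\vartheta+\tO(\rho^{1/3}).\qedhere
\]
\end{proof}

\subsection{Testing against Bessel functions}

Let $\xi=(x_1+ix_2)/\rho_1$. Note that $|\xi|^{K_0}\le C$ on $D$. For $2\le k\le K_0$, put
\[
H_k=\xi^k\,b_k(r/\rho),\qquad b_k(t)=\sum_{l\ge0}\frac{(-j^2t^2/4)^l}{l!\,(k+1)\cdots(k+l)},\qquad H_{-k}=\overline{H_k}.
\]
The function $H_k$ is a multiple of $J_k(jr/\rho)e^{ik\vartheta}$, so $(\Delta+\mu_0)H_k=0$. As a function of $x/\rho$, the factor $b_k$ equals $1+O(1/k)$ in $C^2$ norm. Green's formula gives
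\[
\mathsf Q(H_{\pm k})=\nu_k\int_0^{2\pi}Fe^{\pm ik\vartheta}\dd\vartheta,\qquad\nu_k=\sum_{l\ge0}\frac{(k+1+2l)(-\varrho)^l}{l!\,(k+1)\cdots(k+l)},
\]
where $\varrho=j^2\rho_1^2/(4\rho^2)<3/2$. For $k\ge2$, this series is alternating with decreasing terms. Its first term is $k+1$, and its second is at most $5/2$ in absolute value. Hence
\begin{equation}\label{nu}
k/4\le k-3/2\le\nu_k\le k+1\qquad(k\ge2).
\end{equation}

For the radial mode, take $H_0=(\Phi+r\Phi')/\rho$. It satisfies $(\Delta+\mu_0)H_0=-2\mu_0\Phi/\rho$, so
\[
\mathsf Q(H_0)=\nu_0\int_0^{2\pi}F\,\dd\vartheta+\frac{2\mu_0}\rho\int_{B_1}v\Phi,\qquad\nu_0=(r\partial_rH_0+H_0)(\rho_1)=-2\sqrt h+o(1).
\]
The last term of $\mathsf Q(H_0)$ is $\tO(1)$. Indeed, $\int\tilde\phi^2=\int\Phi_+^2+O(\rho^2)$, so by \eqref{st2},
\[
2\int_Bv\Phi=-\int(\tilde\phi-\Phi_+)^2+O(\rho^2)=\tO(\rho^3),
\]
and $B\setminus B_1$ contributes at most $C\rho\sqrt\Lambda\cdot s\sqrt{\rho s}\lessapprox\rho^3$.

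Note also that $\int_B\Phi H_k=0$ for every $k\in\mathcal K$. For $k\ne0$ this holds by symmetry, and for $k=0$ by an integration by parts.

Write $\operatorname{sign}F^\circ=\sum_k\varsigma_ke^{ik\vartheta}$, so that $\sum_k|\varsigma_k|^2\le1$. Define the real function
\[
H^*=\sum_{k\in\mathcal K}\frac{\varsigma_k}{\nu_{|k|}}H_k .
\]
By the above, $\mathsf Q(H^*)=\|F^\circ\|_{L^1}+\tO(1)$ and $\int_B\Phi H^*=0$.

Let us check that $H^*$ satisfies \eqref{smooth}. By \eqref{nu} and the Cauchy--Schwarz inequality, $|H^*|\le C$ and $|\nabla^2H^*|\le CK_0^{3/2}\rho^{-2}\le C\rho^{-3/2}$. For the gradient, we use
\[
\nabla H_k/\nu_k=\rho_1^{-1}\xi^{k-1}(1,i)+O\big(1/(k\rho)\big)\qquad(k\ge2).
\]
The error terms sum to $O(1/\rho)$. The polynomial $\sum_{k=2}^{K_0}\varsigma_k\xi^{k-1}$ is $O(\log\rho)$ on $\{|\xi|=1\}$, by the $L^1$ bound on the Dirichlet kernel. By the maximum principle, it is at most $C\max(1,|\xi|^{K_0})\log\rho$ everywhere. So $|\nabla H^*|\le C\rho^{-1}\log\rho$ on $D$.

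The arcs attached to the four directions overlap and cover the circle. Fix a smooth partition of unity $\chi_1,\dots,\chi_4$ of the plane, varying on the scale $\rho$, such that $\chi_\iota$ is admissible for direction $\iota$. Let $L^{(\iota)}_\Omega$ be the functional for that direction, extended to complex functions by linearity. Apply Lemma~\ref{lem:first} to each $\chi_\iota H^*$, and then use \eqref{asym}. If $\alpha(\Omega)\ge\ell^p\rho^{4/3}$ with $p$ large enough, we get
\[
\sum_{\iota=1}^4L^{(\iota)}_\Omega(\chi_\iota H^*)=2\|F^\circ\|_{L^1}+\tO(\rho^{1/3})\ge c\,\alpha(\Omega)/\rho .
\]
On the other hand, put $\langle k\rangle=\max(1,|k|)$. By linearity, \eqref{nu} and the Cauchy--Schwarz inequality, the left-hand side is at most
\[
C\sqrt{\log\rho}\ \max_{\iota,\ k\in\mathcal K}\ \langle k\rangle^{-1/2}\big|L^{(\iota)}_\Omega(\chi_\iota H_k)\big| .
\]
Finally, $|\chi_\iota H_k|\le C$ and $|\nabla(\chi_\iota H_k)|\le C\rho^{-1}(1+\langle k\rangle|\xi|^{\langle k\rangle-1})$. So the four functions $\pm\operatorname{Re}(\chi_\iota H_k)$ and $\pm\operatorname{Im}(\chi_\iota H_k)$ have size $(1,\langle k\rangle)$. As $\iota$ and $k$ vary, they form the list required in Proposition~\ref{prop:dir}.\qed

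\appendix
\section{Stability of the disc}\label{app}

We prove Lemma~\ref{lem:stab}. We use two published inequalities for a bounded open set $G\subset\RR^2$ of area $\pi R^2$. Let $u_G\ge0$ be a first Dirichlet eigenfunction, normalized in $L^2$ and extended by zero. The Krahn--Szeg\H o inequality \cite[Chapter 4]{Hen} states that $\lambda_2(G)\ge2j^2/R^2$. After scaling, \cite[Theorem 1.1]{AKN} states that
\begin{equation}\label{AKN}
\inf_{y\in\RR^2}\Big\{R^{-4}|G\,\triangle\,B(y,R)|^2+\int(u_G-u_{B(y,R)})^2\Big\}\le C\big(R^2\lambda_1(G)-j^2\big).
\end{equation}

\begin{proof}[Proof of Lemma~\ref{lem:stab}]
Write $\phi=\phi_U$ and $G=\tilde U$, and let $|G|=\pi R^2$. The assumptions give
\begin{equation}\label{contJ}
\int|\nabla\tilde\phi|^2+h|G|\le\cJ_*+C\Lambda,\qquad\int\tilde\phi^2=\tfrac n4+O(\rho^2).
\end{equation}

\medskip\noindent\emph{Step 1: $L^2$ estimates.} By \eqref{FK} and \eqref{contJ}, $|R-\rho|\le C\sqrt\Lambda$, and the Rayleigh quotient of $\tilde\phi$ is at most $j^2R^{-2}(1+C\Lambda\rho^{-2})$. The Krahn--Szeg\H o inequality then shows that $\tilde\phi/\|\tilde\phi\|_{L^2}$ is within $C\sqrt\Lambda/\rho$ of $u_G$ in $L^2$. By \eqref{AKN}, there is $y$ such that
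\[
|G\,\triangle\,B(y,R)|\le C\rho\sqrt\Lambda,\qquad\|u_G-u_{B(y,R)}\|_{L^2}\le C\sqrt\Lambda/\rho .
\]
Hence $\alpha(U)\le C\rho\sqrt\Lambda$. As $U$ is centered, the first bound in \eqref{st1} follows, and $|y|\le C\sqrt\Lambda$. The second bound follows from the first and from $|\cJ(U)-\cJ_*|\le C\Lambda$. Replacing $B(y,R)$ by $B$ changes the normalized eigenfunction by $O(\sqrt\Lambda/\rho)$ in $L^2$, so
\begin{equation}\label{L2}
\int(\tilde\phi-\Phi_+)^2\le C\rho^2\Lambda .
\end{equation}

\medskip\noindent\emph{Step 2: the gradient.} Let $P=|\nabla\Phi|^2+\mu_0\Phi^2$, so that $W=h-P+2\mu_0\Phi^2$. We have $P(\rho)=h$ and $P'=-2(\Phi')^2/r\le0$. So $h-P$ has the sign of $r-\rho$. By scaling,
\[
|h-P|\ge c\,\min(1,|r-\rho|/\rho).
\]
Since $\tilde\phi\in H^1_0(G)$, we have $\int(\nabla\tilde\phi\cdot\nabla\Phi-\mu_0\tilde\phi\Phi)=0$. Also $\int_BW=h|B|$ and $\cJ_*=\mu_0n/4+h|B|$, where $|B|$ is the area. Hence
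\[
\int|\nabla\tilde\phi|^2+h|G|-\cJ_*=\int_G(|\nabla v|^2-\mu_0v^2)+\int(\one_G-\one_B)W+O(1).
\]
On $G\setminus B$ we have $2\Phi^2-v^2\ge-2\tilde\phi^2$. On $B\setminus G$ we have $\Phi^2=(\tilde\phi-\Phi_+)^2$. So the right-hand side is at least
\[
\int_G|\nabla v|^2+\int_{G\triangle B}|h-P|-2\mu_0\int(\tilde\phi-\Phi_+)^2-C .
\]
With \eqref{contJ} and \eqref{L2}, we obtain
\begin{equation}\label{calib}
\int_G|\nabla v|^2+\int_{G\triangle B}\min\Big(1,\frac{|r-\rho|}\rho\Big)\le C\Lambda .
\end{equation}
As $\Phi^2\le C\rho^2\min(1,|r-\rho|/\rho)$, we also have $\int_Gv^2\le C\rho^2\Lambda$. This proves \eqref{st2}.

\medskip\noindent\emph{Step 3: outside the disc.} The second bound in \eqref{st3} follows from \eqref{calib}. By \eqref{dFK}, we may then apply Lemma~\ref{lem:decay} with $A=B(0,\rho+s/2)$ and with its parameter $R$ equal to $\ell^3\rho^{2/3}$. Since $\ell^4\rho^{2/3}<s/2$, this gives the third bound.

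\medskip\noindent\emph{Step 4: inside the disc.} Put $B_2=B(0,\rho-s/2)$. By \eqref{calib}, $|B_2\setminus G|\le C\Lambda\rho/s$. On this set $\nabla v=-\nabla\Phi$ is bounded, so
\[
\int_{B_2}|\nabla v|^2\le C\Lambda\rho/s=C\ell^5\rho^{4/3}.
\]
Let $x\in\sC$ be a site. Since $\tilde\phi$ is piecewise affine, $v(x)$ differs from the mean of $v$ on $B(x,1)$ by at most $C+C\|\nabla v\|_{L^2(B_2)}$. Join $B(x,1)$ to $B(0,\rho/2)$ by a chain of $O(\log\rho)$ discs in $B_2$, in which consecutive discs have comparable radii and overlap in a fixed proportion. By the Poincar\'e inequality, the means of $v$ on consecutive discs differ by at most $C\|\nabla v\|_{L^2(B_2)}$. The mean on $B(0,\rho/2)$ is $O(\sqrt\Lambda)$, by \eqref{L2}. Therefore $|v(x)|\le C\ell^3\rho^{2/3}$, whereas $\Phi(x)\ge cs=c\ell^5\rho^{2/3}$. So $\phi(x)>0$, and $x\in U$.
\end{proof}

\end{document}
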